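\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mf}{\mathfrak{m}^\flat}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\st}[1]{{}^*\!#1}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\title{Teichm\"uller points and the Tate--Voloch problem over arbitrary complete extensions of $\Q_p$}
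\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tate--Voloch and Scanlon showed that the torsion points of a semiabelian variety which do not lie on a given subvariety stay at a positive $p$-adic distance from it, provided that the semiabelian variety is defined over $\overline{\Q}_p$. Scanlon's argument rests on the Galois group of a local field. In this paper, we prove the same statement for every semiabelian variety over every complete valued extension of $\Q_p$, with no restriction on the residue field. To this end we show that the limits, in the Berkovich space, of points of a finite rank subgroup are translates of Teichm\"uller points, and that their Zariski closures are cosets.
\end{abstract}

\tableofcontents

\section{Introduction}

Tate and Voloch conjectured that a torsion point of a semiabelian variety over $\mathbb{C}_p$ cannot be very close to a subvariety without lying on it, and they proved this for tori (\cite{TV}). Scanlon, extending a method of Hrushovski, proved it for semiabelian varieties defined over $\overline{\Q}_p$ (\cite{Sc1}, \cite{Sc2}), and Corpet gave another proof (\cite{Cor}). These proofs use the Galois group of a local field of definition. Related results are the explicit bound of R\"ossler for curves (\cite{Ros}), the theorem of Serban for formal groups (\cite{Ser}), and the analogue of de Jong--Looper--Shokrieh over local fields of characteristic $p$ (\cite{JLS}). See \cite{Vol} for a survey. In this paper, we remove all hypotheses on the field of definition, and we allow ground fields much larger than $\mathbb{C}_p$.

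Let $K$ be an algebraically closed extension of $\Q_p$, complete for an absolute value extending the $p$-adic one. Its residue field $k$ may be any algebraically closed field of characteristic $p$. Let $A$ be a semiabelian variety over $K$ and $X\subset A$ a closed subscheme. We fix a locally closed embedding of $A$ in a projective space and homogeneous equations $F_1,\dots,F_r$ of the closure of $X$, and we put
\[d(P,X):=\max_j\frac{|F_j(P)|}{\|P\|^{\deg F_j}},\]
where $\|P\|$ is the largest absolute value of a homogeneous coordinate of $P$.

\begin{thm}[see Theorem \ref{mainTV}]\label{intro1}
There is a constant $c>0$ such that every torsion point $P\in A(K)$ either lies on $X$ or satisfies $d(P,X)\ge c$.
\end{thm}

The original conjecture is the case $K=\mathbb{C}_p$, where $k=\overline{\F}_p$. Our main concern is a residue field which is transcendental over $\F_p$, so that the reduction of $A$ need not be defined over a finite field. This happens for families. For example, let $E_1,E_2$ be elliptic curves over $\Q(s)$ in Weierstrass form, and extend the $p$-adic Gauss norm to an algebraic closure of $\Q(s)$. By Theorem \ref{intro1}, the chordal distance between $x(P_1)$ and $x(P_2)$, for torsion points $P_i$ of $E_i$, is zero or bounded below by a positive constant.

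Theorem \ref{intro1} is deduced from a statement on the Berkovich space $A^\an$. We call $\xi\in A^\an$ a {\em limit point} of a subgroup $\Gamma\subset A(K)$ if it is the limit of a sequence in $\Gamma$ along a non-principal ultrafilter.

\begin{thm}[see Theorem \ref{maincoset}]\label{intro2}
Assume $\dim_\Q(\Gamma\otimes\Q)<\infty$. Then the Zariski closure of every limit point of $\Gamma$ is a translate of a semiabelian subvariety of $A$.
\end{thm}

The proof is built on {\em Teichm\"uller points}. These are the canonical lifts of $p$-divisible sequences of points of the reduction $G$ of $A$, with values in extensions of $k$ (see Section \ref{sectheta}). We establish two implications:
\[(\text{limit point})\Rightarrow(\text{translate of a Teichm\"uller point})\Rightarrow(\text{point of $A(K)$, or infinite stabilizer}),\]
where the stabilizer is that of the Zariski closure. Theorem \ref{intro2} follows on dividing by this stabilizer.

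For the first implication, we pass to characteristic $p$ and expand a point of an ultrapower of the formal group of $G$ in terms of rapidly increasing valuation (see Section \ref{secultra}). Each term is a Frobenius twist of an almost standard point. The Frobenius map does not preserve $G$, and we control its effect by a theorem of Oort--Zink. For the second implication, we deform a Teichm\"uller point, and produce a tangent vector to its Zariski closure which is rational over $K$ (see Section \ref{sectangent}). The Manin--Mumford theorem is not used. The constant $c$ is not effective.

Several ingredients have precedents. The lifting of $p$-divisible sequences comes from Drinfeld's proof of the Serre--Tate theorem (\cite{Kat}), and we use it in the form of the universal cover of \cite{SW}. Raynaud studied torsion points through $p$-divisible lifts (\cite{Ray}). Xie and Qiu applied tilting to problems of Manin--Mumford and Tate--Voloch type (\cite{Xie}, \cite{Qiu}). Sums of Frobenius twists of points also appear in the $F$-sets of Moosa--Scanlon (\cite{MS}).

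\begin{notation}
We write $v$ for the valuation of $K$, with $v(p)=1$, and $\cO$ for its valuation ring. Except in Section \ref{secproof}, we assume that $v(K^\times)=\R$. All commutative groups, including tori, are written additively. A {\em coset} is a translate of a semiabelian subvariety. We fix a non-principal ultrafilter $\cU$ on $\mathbb{N}$. Limits of sequences indexed by $n$, and the words ``almost all $n$'', refer to $\cU$.
\end{notation}

\section{Teichm\"uller points on semiabelian formal groups}

We first recall tilting and define Teichm\"uller points. We then compare the formal group of the special fibre with a formal group over a finite field, and study tangent vectors at Teichm\"uller points.

In this section, $\cG$ is a $p$-adic formal group scheme over $\cO$ which is an extension of a formal abelian scheme by the completion of a split torus $T$. We denote its special fibre by $G$, the completion of $G$ at the origin by $\wh G$, and the $K$-vector space $\mathrm{Lie}(\cG)[1/p]$ by $\mathfrak g$.

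\subsection{Tilting and Witt vectors}

Let $K^\flat$ be the tilt of $K$ (see \cite{Sch}, Section 3). It is a complete algebraically closed field of characteristic $p$ with residue field $k$. We denote its valuation by $v$, its valuation ring by $\cO^\flat$ and the maximal ideal by $\mf$. There is a multiplicative map $\sharp:K^\flat\to K$ which preserves $v$ and satisfies
\begin{equation}\label{sharp}
v\big((x+y)^\sharp-x^\sharp-y^\sharp\big)\ge1+\min(v(x),v(y)).
\end{equation}
We fix a homomorphism $\R\to K^{\flat\times}$, $r\mapsto t^r$, with $v(t^r)=r$. Then $\sharp$ induces $\cO^\flat/t\cong\cO/p$. We also fix a coefficient field $k\subset\cO^\flat$. This makes $\cO/p$ a $k$-algebra and $\cO$ a $W(k)$-algebra.

\begin{defn}
For a perfect $k$-algebra $S$, let $\cO_S$ be the $p$-adic completion of $W(S)\otimes_{W(k)}\cO$.
\end{defn}

We have $\cO_S/p=S\otimes_k\cO/p$. If $C$ is a $p$-adically complete $\cO$-algebra, every $k$-algebra homomorphism $S\to C/p$ lifts uniquely to an $\cO$-algebra homomorphism $\cO_S\to C$. The lift sends $[s]$ to $\lim_m s_m^{p^m}$, where $s_m$ lifts the image of $s^{1/p^m}$.

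Let $\kappa\supset k$ be a perfect field with $k$-basis $(e_i)$. Every element of $\cO_\kappa$ is uniquely a sum $\sum c_i[e_i]$ with $c_i\in\cO$ tending to $0$, so it is an element of $\cO$ times a unit. Hence $K_\kappa:=\cO_\kappa[1/p]$ is a complete valued extension of $K$. For the same reason, an $\cO$-algebra homomorphism from $\cO_\kappa$ to the valuation ring of a valued extension of $K$ is isometric.

\subsection{Teichm\"uller points}\label{sectheta}

The group scheme $\cG\otimes\cO/p$ descends to a $k$-subalgebra of $\cO/p$ generated by finitely many elements of the maximal ideal. Hence we can fix $0<\varepsilon\le1$ and, with $\varpi:=(t^\varepsilon)^\sharp$, an isomorphism
\[\cG\otimes\cO/\varpi\cong G\otimes_k\cO/\varpi\]
which is the identity on $T$ and on the special fibre.

For a $k$-algebra $S$, let $\wt G(S)$ be the group of sequences $x=(x^{(m)})_{m\ge0}$ in $G(S)$ with $px^{(m+1)}=x^{(m)}$.

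\begin{defn}
Let $C$ be a $p$-adically complete $\cO$-algebra. We define
\[\theta:\wt G(C/\varpi)\longrightarrow\cG(C),\qquad\theta(x):=\lim_{m\to\infty}p^m\wh x^{(m)},\]
where $\wh x^{(m)}\in\cG(C)$ is any lift of $x^{(m)}$. If $\kappa\supset k$ is an algebraically closed field and $\eta\in\wt G(\kappa)$, we call $\theta(\eta)\in\cG(\cO_\kappa)$ a {\em Teichm\"uller point}.
\end{defn}

Multiplication by $p$ sends a point which is $0$ modulo $\varpi^j$, for $j\ge1$, to a point which is $0$ modulo $\varpi^{j+1}$. Thus the limit exists, it is independent of the lifts, and
\begin{equation}\label{thetacong}
\theta(x)\equiv p^m\wh x^{(m)}\pmod{\varpi^{m+1}}.
\end{equation}
The map $\theta$ is a homomorphism, functorial in $C$. On $T(\kappa)\subset\wt G(\kappa)$ it is the usual Teichm\"uller lift. The map $x\mapsto(\theta(p^{-m}x))_m$ is an isomorphism from $\wt G(C/\varpi)$ to $\varprojlim_p\cG(C)$, whose inverse is reduction.

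The same argument in characteristic $p$ gives $\wt G(\cO^\flat)=\wt G(\cO^\flat/t^\varepsilon)=\wt G(\cO/\varpi)$. An isogeny of connected $p$-divisible groups over $k$ divides a power of Frobenius, so it is bijective on points with values in $\mf$. In particular $\wh G(\mf)$ is a $\Q_p$-vector space, and
\[\wt G(\cO^\flat)=\wt G(k)\oplus\wh G(\mf).\]
For a point $u$ of a formal group with values in $\mf$, let $v(u)$ be the least valuation of its coordinates. Homomorphisms of formal groups over $k$ do not decrease $v$, and $v(pu)\ge p\,v(u)$.

\begin{lem}\label{finiterank}
Let $\Gamma\subset\cG(\cO)$ be a subgroup of finite rank. There is a finite-dimensional $\Q_p$-subspace $V\subset\wh G(\mf)$ such that $\Gamma\subset\theta(\wt G(k)\oplus V)$.
\end{lem}
\begin{proof}
Since $\cG(\cO)$ is $p$-divisible, $\theta:\wt G(\cO^\flat)\to\cG(\cO)$ is surjective. Its kernel is the $p$-adic Tate module of $\cG$, a finitely generated $\Z_p$-module. Let $\mathrm{pr}$ be the projection to $\wh G(\mf)$. By (\ref{thetacong}) we have $v(\mathrm{pr}(x))\ge\varepsilon$ for $x\in\ker\theta$. Hence $\mathrm{pr}$ is continuous, and so $\Z_p$-linear, on $\ker\theta$. Choose $x_1,\dots,x_r$ whose images under $\theta$ lie in $\Gamma$ and span $\Gamma\otimes\Q$. We take for $V$ the span of $\mathrm{pr}(\ker\theta)$ and the $\mathrm{pr}(x_i)$.
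\end{proof}

\subsection{The Oort--Zink theorem}\label{secOZ}

\begin{thm}[Oort--Zink]\label{OZ}
Let $Y$ be a $p$-divisible group with constant Newton polygon over a noetherian normal domain $R$ of characteristic $p$, and let $R'$ be a perfect $R$-algebra. Then $Y_{R'}$ is isogenous to a finite direct sum $\bigoplus_{a\ge0}Y_a$ such that, for some power $q$ of $p$, each $p^{-a}\mathrm{Fr}_q:Y_a\to Y_a^{(q)}$ is an isomorphism.
\end{thm}
\begin{proof}
See \cite{OZ}, Theorem 2.1 and Proposition 1.3.
\end{proof}

\begin{prop}\label{model}
There exist
\begin{enumerate}
\item a finite field $\F_q\subset k$ and a connected $p$-divisible group $H=\bigoplus_{a\ge1}H_a$ over $\F_q$, whose Frobenius endomorphism $\pi$ equals $p^a$ on $H_a$,
\item a finitely generated $\F_q$-algebra $R\subset k$ and a semiabelian model of $G$ over $R$,
\item a homomorphism of formal groups $\iota:H\to\wh G$, defined over the integral closure $\overline R$ of $R$ in $k$, which is an isogeny over $k$.
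\end{enumerate}
\end{prop}
\begin{proof}
Choose a model of $G$ over a finitely generated subring $R\subset k$. After localizing, $R$ is normal and $G[p^\infty]$ is a $p$-divisible group with constant Newton polygon. We apply Theorem \ref{OZ} with $R'=\overline R$, and we adjoin $\F_q$ to $R$. The isomorphism $p^{-a}\mathrm{Fr}_q$ gives a bijective $q$-linear operator on the Hopf algebra of $Y_a[p^m]$. Every finite \'etale cover of $\mathrm{Spec}\,\overline R$ splits, so the fixed vectors form an $\F_q$-structure on this Hopf algebra. Thus $Y_a$ descends to a group $H_a$ over $\F_q$ with $\pi=p^a$. The group $H_0$ is \'etale and the others are connected. We discard $H_0$.
\end{proof}

We fix these data, and coordinates on each $H_a$ over $\F_q$, so that $\pi$ raises the coordinates to the $q$-th power. Choose $e$ such that $\pi^e$ factors through $\iota$ over $k$. Then $\iota:H(\mf)\to\wh G(\mf)$ is bijective, and
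\begin{equation}\label{compare}
v(u)\le v(\iota u)\le q^e\,v(u).
\end{equation}

\subsection{Tangent vectors at Teichm\"uller points}\label{sectangent}

\begin{prop}\label{tangent}
Let $\kappa\supset k$ be algebraically closed, and let $\eta\in\wt G(\kappa)$ with $\eta\notin\wt G(k)$. Let $\Omega$ be the set of the points $\sigma(\theta(\eta))-\theta(\eta)$, where $\sigma$ runs over the $\cO$-algebra endomorphisms of $\cO_\kappa$. Let $f_1,\dots,f_r$ be analytic functions near $0$ on $\mathfrak g\otimes_KK_\kappa$ which vanish at $\log Q$ for all $Q\in\Omega$ sufficiently close to $0$. Then the linear parts $\omega_1,\dots,\omega_r$ of the $f_j$ have a common non-zero zero in $\mathfrak g$.
\end{prop}
\begin{proof}
For a perfect $k$-algebra $S$, let $\mathfrak n_S$ be the ideal of series without constant term in the perfect ring $\bigcup_mS[[z^{1/p^m}]]$. The group $\wh G(\mathfrak n_S)$ is uniquely $p$-divisible, and $\iota$ identifies it with $H(\mathfrak n_S)$. For $\tau\in\mf$, the substitution $z=\tau$ maps this ring to $S\otimes_k\cO^\flat/t=\cO_S/p$. For $h\in H(\mathfrak n_S)$, we put
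\[\Theta(h,\tau):=\theta\big(((p^{-m}\iota h)(\tau))_m\big)\in\cG(\cO_S).\]
This is additive in $h$. If $h\in H(zS[[z]])$ and $v(\tau)\ge1$, then $\Theta(h,\tau)\equiv0\pmod\varpi$. In this case $\ell(h,\tau):=\log\Theta(h,\tau)$ is defined, and it is bounded independently of $h$ and $\tau$. Below, $\tau$ always satisfies $v(\tau)\ge1$.

{\em Step 1: a deformation of $\eta$.} Since $\eta^{(0)}\notin G(k)$, some affine coordinate $x$ of $\eta^{(0)}$ is transcendental over $k$. Complete $x$ to a transcendence basis of $\kappa/k$, send $x$ to $x+z$, and fix the other basis elements. This map extends to the perfect closure and then, by Hensel's lemma, to a $k$-embedding $\delta:\kappa\to\bigcup_m\kappa[[z^{1/p^m}]]$ which is the identity modulo $\mathfrak n_\kappa$. We have $\delta(\eta^{(0)})-\eta^{(0)}=\iota h$ with $0\ne h\in H(\mathfrak n_\kappa)$. After renaming a $p$-power root of $z$, we may assume that $h\in H(z\kappa[[z]])$.

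The composite of $\delta$ and $z\mapsto\tau$ lifts to an endomorphism of $\cO_\kappa$, which sends $\theta(\eta)$ to $\theta(\eta)+\Theta(h,\tau)$. Hence $\Theta(h,\tau)\in\Omega$.

Write $h=\sum h_a$ with $h_a$ in $H_a$. Let $h_a^{[N]}$ be obtained from $h_a$ by taking $q^N$-th roots of the coefficients. Then $h_a(z^{q^N})=\pi^Nh_a^{[N]}$, and therefore
\[\ell(h,\tau^{q^N})=\sum_ap^{aN}\ell(h_a^{[N]},\tau).\]
From now on, $a$ is the least index with $h_a\ne0$, and $d$ is the order of $h_a$ in $z$. For large $N$ the left hand side is a zero of $f_j$ of size $O(|p|^{aN})$. So its image under $\omega_j$ is $O(|p|^{2aN})$. Dividing by $p^{aN}$, we get, uniformly in $\tau$,
\begin{equation}\label{decay}
\big|\omega_j\big(\ell(h_a^{[N]},\tau)\big)\big|=O(|p|^N).
\end{equation}

{\em Step 2: for every $m$, there is a polynomial point $h'\in H_a(zk[[z]])$ of order $d$ such that}
\begin{equation}\label{congruence}
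\omega_j(\ell(h',\tau))\in p^m\cO_\kappa\quad\text{\em for all $j$ and $\tau$.}
\end{equation}
If a point of $H_a(z\kappa[[z]])$ has order at least $q^N$, then it is $p^{aN}$ times a point of $H_a(\mathfrak n_\kappa)$ of order at least $1$. Hence there is $M>d$ such that the condition (\ref{congruence}), for $h'\in H_a(z\kappa[[z]])$, depends only on $h'$ modulo $z^M$. Let $\mathbb A$ be the affine space over $\F_q$ of points of $H_a$ whose coordinates are linear combinations of $z^d,\dots,z^{M-1}$. Let $Z\subset\mathbb A(\kappa)$ be the set defined by (\ref{congruence}).

The set $Z$ is Zariski closed. Indeed, let $S$ be the perfection of the coordinate ring of $\mathbb A_\kappa$, and apply $\omega_j\circ\ell$ to the universal point. After multiplication by a fixed power of $p$, each condition asks that an element of $W_{m'}(S)\otimes_{W(k)}\cO/p^{m'}$ vanish at $h'$, for some $m'$. The module $\cO/p^{m'}$ is flat, hence free, over $W_{m'}(k)$. So this is the vanishing of finitely many Witt vectors, which is a closed condition.

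By (\ref{decay}), the truncation of $h_a^{[N]}$ lies in $Z$ for large $N$. The Zariski closures of the tails of this sequence stabilize at a closed subset $Z_\infty\subset Z$. It is invariant under the automorphism $x\mapsto x^q$ of $\kappa$, so it is defined over $\F_q$. It meets the open set of points of order exactly $d$. Hence it contains such a point with coefficients in $\overline{\F}_p\subset k$.

{\em Step 3: there is $c>0$, independent of $m$ and $h'$, such that $|\ell(h',\tau)|\ge c$ for some $\tau$.} Choose $N$ with $2dq^{e-N}<\varepsilon$. For $1\le v(\tau)\le2$, put $y(\tau):=\theta(\iota\pi^{-N}h'(\tau))\in\cG(\cO)$. We have $v(h'(\tau))=d\,v(\tau)$. By (\ref{thetacong}) and (\ref{compare}), it follows that $y(\tau)\not\equiv y(\tau')\pmod\varpi$ whenever $v(\tau)\ne v(\tau')$. So the $y(\tau)$ take infinitely many values modulo $\varpi$.

Choose $c$ so small that $\exp(p^{-aN}\nu)$ is defined and is $0$ modulo $\varpi$ whenever $|\nu|<c$. Suppose that $|\ell(h',\tau)|<c$ for all $\tau$. Since $p^{aN}y(\tau)=\Theta(h',\tau)$, the point
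\[p^{aN}\big(y(\tau)-\exp(p^{-aN}\ell(h',\tau))\big)\]
is $0$ modulo $\varpi$ and has logarithm $0$. The points with these two properties are killed by a fixed power of $p$, so they are finite in number. Thus the $y(\tau)$ take finitely many values modulo $\varpi$, a contradiction.

Since $h'$ has coefficients in $k$, the vector $\ell(h',\tau)$ belongs to $\mathfrak g$. Steps 2 and 3 therefore give $\nu_m\in\mathfrak g$ with $|\nu_m|\ge c$ and $\omega_j(\nu_m)\to0$. All norms on $\mathfrak g$ are equivalent, so the seminorm $\max_j|\omega_j(\cdot)|$ is not a norm.
\end{proof}

\section{Ultrapowers of $p$-adic subspaces of formal groups}\label{secultra}

This section takes place in characteristic $p$. Here $G$ is an arbitrary semiabelian variety over $k$, to which Section \ref{secOZ} applies. The goal is Theorem \ref{infinitesimal}.

\subsection{Scales of valuations}

We denote by $\st Y$ the ultrapower of a set $Y$ with respect to $\cU$. Put $\bK:=\st K^\flat$ and $\bk:=\st k$. These fields are algebraically closed. The valuation $v$ of $\bK$ has values in $\st\R$, and $\bk\subset\bK$ maps isomorphically onto the residue field. For $\alpha\in\st\R$, we have an element $t^\alpha\in\bK$ of valuation $\alpha$.

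Let $\alpha,\beta\in\st\R$ with $\beta>0$. We write $\alpha\ll\beta$ if $m|\alpha|<\beta$ for all $m\in\mathbb N$, and $\alpha\lesssim\beta$ if $|\alpha|\le m\beta$ for some $m\in\mathbb N$. Positive elements have the {\em same scale} if $\alpha\lesssim\beta\lesssim\alpha$. We call $\alpha$ {\em infinitesimal} if $\alpha\ll1$, and {\em infinite} if it exceeds every real number. For a subset $L$, the notation $L\ll\beta$ applies to all its elements.

By a {\em value} of a field $F$ with $\bk\subset F\subset\bK$, we mean a positive element of $v(F^\times)$. If $L\subset\st\R$ is a subgroup, the values of $\bk(t^L)$ are the positive elements of $L$.

\begin{lem}\label{disjoint}
Let $F,F'$ be subfields of $\bK$ containing $\bk$, such that $\alpha\ll\alpha'$ for all values $\alpha$ of $F$ and $\alpha'$ of $F'$. Then $F$ and $F'$ are linearly disjoint over $\bk$. Every non-zero element of $FF'$ has the form $ff'(1+r)$ with $f\in F$ and $f'\in F'$, where $r=0$ or $v(r)\ge\alpha'/2$ for some value $\alpha'$ of $F'$. In particular, every value of $FF'$ has the scale of a value of $F$ or of $F'$.
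\end{lem}
\begin{proof}
Since $\bk$ is the residue field, a finite-dimensional $\bk$-subspace of $F'$ has a basis $(b_j)$ with distinct valuations. In a sum $\sum f_jb_j$ with non-zero $f_j\in F$, the valuations of the terms are distinct and are ordered like the $v(b_j)$. So the sum is non-zero and has the stated form. The elements of this form are closed under quotients.
\end{proof}

\subsection{Leading terms}

We regard $\st{(\wh G(\mf))}$ as a subgroup of $G(\bK)$. For a $\bK$-point $x$ of a variety over $\bk$, we denote by $\bk(x)$ the field generated by its affine coordinates.

\begin{defn}
A point $y\in G(\bK)$ is {\em pure of scale $\lambda$}, for $0<\lambda\in\st\R$, if all values of $\bk(t^{\lambda\R},y)$ belong to $\lambda\R$.
\end{defn}

The algebra $D:=\mathrm{End}(\wh G)\otimes\Q$ is finite-dimensional over $\Q_p$. Hence every finite-dimensional subspace of $\wh G(\mf)$ is contained in a $D$-stable one.

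\begin{prop}\label{leading}
Let $V\subset\wh G(\mf)$ be a $D$-stable finite-dimensional subspace, and let $0\ne u\in\st V$. There are $\lambda$ of the same scale as $v(u)$ and a non-zero $y\in\st V$, pure of scale $\lambda$, such that $u=y$ or $\lambda\ll v(u-y)$.
\end{prop}
\begin{proof}
Put $W:=\iota^{-1}(V)\subset H(\mf)$. It is stable under $\mathrm{End}(H_k)\otimes\Q$, and in particular under $\pi^{\pm1}$. For real $c>0$, the $\Z_p$-module $W_c:=\{x\in W: v(x)\ge c\}$ spans $W$ and contains no line, so it is a lattice. Thus $W_1\setminus W_q$ is compact. Since $\pi$ multiplies valuations by $q$, we can write
\[u=\iota\pi^Nu_1,\qquad N=(N_n)\in\st\Z,\quad u_1\in\st{(W_1\setminus W_q)}.\]
By compactness, there is $u_0\in W_1\setminus W_q$ such that $v(u_1-u_0)$ is infinite. Put $\lambda:=q^N$.

After localizing $R$, we choose an affine open neighbourhood of the zero section of $G$ over $R$, with coordinates $X_1,\dots,X_s$ vanishing on this section. In these coordinates, $\iota$ is a tuple of power series over $\overline R$. For an $\F_q$-homomorphism $\varphi:\overline R\to k$, let $\iota_\varphi$ be obtained by applying $\varphi$ to the coefficients. It is a homomorphism from $H_k$ to the formal group of $G\otimes_{R,\varphi}k$. Let $\varphi_n$ be the $q^{-N_n}$-th power map, and put $\iota':=(\iota_{\varphi_n})_n$. Each $\iota_{\varphi_n}$ is an isogeny satisfying (\ref{compare}).

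The automorphism $x\mapsto x^{q^N}$ of $\bK$ preserves $\bk$, multiplies $v$ by $\lambda$, and sends $\iota'(y_0)$ to $\iota\pi^Ny_0$ for $y_0\in\st W$. In view of (\ref{compare}), it is enough to find $y_0\in\st W$ such that $v(y_0-u_0)$ is infinite and all values of $\bk(t^\R,\iota'(y_0))$ are real. We then take $y=\iota\pi^Ny_0$.

Let $g\in\bk[t^\R][X_1,\dots,X_s]$ and $\rho\in\R$. By truncating the power series, we see that, modulo elements of valuation $>\rho$, the element $g(\iota'(u_0))$ is a finite $\bk$-linear combination of elements of $K^\flat$. We may take these elements to have distinct valuations. Hence $v(g(\iota'(u_0)))$ is real or infinite. Let $I$ be the ideal of those $g$ for which it is infinite. If $v(y_0-u_0)$ is infinite and $g\notin I$, then $v(g(\iota'(y_0)))=v(g(\iota'(u_0)))$ is real. So it remains to arrange that $I$ vanishes at $\iota'(y_0)$.

Choose $g_1,\dots,g_r\in I$ which generate the extension of $I$ to the noetherian ring $\bk(t^\R)[X_1,\dots,X_s]$. Each $g_l$ is a linear combination of monomials in $t^\R$ and the $X_i$. Let $c=(c_n)_n$ be the finite tuple of all their coefficients in $\bk$, and let $C$ be a corresponding tuple of indeterminates. Put
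\[\cS_0:=k\otimes_{\F_q}R[C]\ \subset\ \cS:=k\otimes_{\F_q}\overline R[C].\]
The ring $\cS$ is integral over the finitely generated $k$-algebra $\cS_0$. A $k$-homomorphism $\psi:\cS\to k$ determines polynomials $g_l^\psi$ and a homomorphism $\iota_\psi$. Let $\psi_n$ be given by $(\varphi_n,c_n)$, and let $\mathfrak p$ be the kernel of $(\psi_n)_n:\cS\to\bk$. We claim that
\begin{equation}\label{exact}
\psi(\mathfrak p)=0\ \Longrightarrow\ g_l^\psi(\iota_\psi(u_0))=0\quad(l=1,\dots,r).
\end{equation}
Indeed, fix $l$ and $\rho$. By truncation, there are $a_j\in\cS$ and $e_j\in K^\flat$, with distinct $v(e_j)\le\rho$, such that
\[v\Big(g_l^\psi(\iota_\psi(u_0))-\sum_j\psi(a_j)e_j\Big)>\rho\qquad\text{for every }\psi.\]
Since $g_l\in I$, all $a_j$ lie in $\mathfrak p$. As $\rho$ is arbitrary, (\ref{exact}) follows.

For $\rho\in\mathbb N$, let $\cS_\rho$ be generated over $\cS_0$ by the coefficients of $\iota$ of degree at most $\rho$. The ideal $\mathfrak p\cap\cS_\rho$ is finitely generated, so $\psi_n$ kills it for almost all $n$. Let $\rho_n$ be the largest $\rho\le n$ for which this holds. It is defined for almost all $n$, and it tends to infinity along $\cU$. By the lying-over theorem, the restriction of $\psi_n$ to $\cS_{\rho_n}$ extends to a homomorphism $\psi_n':\cS\to k$ which kills $\mathfrak p$.

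Since $\psi_n'$ and $\psi_n$ agree on $R$, the homomorphism $\iota_{\psi_n'}$ has the same target as the isogeny $\iota_{\varphi_n}$. Thus $\iota_{\psi_n'}=\iota_{\varphi_n}\circ\gamma_n$ with $\gamma_n\in\mathrm{End}(H_k)\otimes\Q$. Put $y_0:=(\gamma_nu_0)_n\in\st W$. As $\psi_n'$ and $\psi_n$ also agree on $C$, (\ref{exact}) shows that the $g_l$ vanish at $\iota'(y_0)$, and hence so does $I$. Finally, $\iota_{\psi_n'}$ and $\iota_{\varphi_n}$ agree up to degree $\rho_n$. By (\ref{compare}), we get $v(\gamma_nu_0-u_0)\ge q^{-e}\rho_n$. So $v(y_0-u_0)$ is infinite.
\end{proof}

\subsection{Fields with infinitesimal values}

Repeated use of Proposition \ref{leading} gives an expansion of $u$ which need not terminate. The following notion allows an induction on $\dim G$. In this subsection, $L$ and $M$, with or without indices, denote finite-dimensional $\Q$-subspaces of $\st\R$.

\begin{defn}
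Let $0<\mu\lesssim\nu$. A $\bK$-point $x$ of a variety over $\bk$ is {\em $(\mu,\nu)$-regular} if, for every $L\ll\nu$, there are $L^-\ll\mu$ and $L^+$ with $L\subset L^-+L^+$, such that all values $\alpha$ of $\bk(t^{L^+},x)$ satisfy $\mu\lesssim\alpha\ll\nu$.
\end{defn}

This depends only on the scales of $\mu$ and $\nu$, and it passes to images under morphisms over $\bk$. A $\bk$-rational point is $(\nu,\nu)$-regular.

\begin{lem}\label{prefix}
If $x$ is $(\mu,\nu)$-regular and $y$ is pure of scale $\lambda\ll\mu$, then $(y,x)$ is $(\lambda,\nu)$-regular.
\end{lem}
\begin{proof}
Given $L$, take $L^-$ and $L^+$ for $x$. Write $L^-=M_1\oplus M_2$, where $M_1$ consists of the elements $\lesssim\lambda$. Each element of $M_1$ is the sum of an element of $\lambda\R$ and an element $\ll\lambda$. Hence $M_1\subset M^-+M^0$ with $M^-\ll\lambda$ and $M^0\subset\lambda\R$. The positive elements $\alpha$ of $M_2$ satisfy $\lambda\ll\alpha\ll\mu$. We apply Lemma \ref{disjoint} successively to the fields
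\[\bk(t^{M^0},y),\qquad\bk(t^{M_2}),\qquad\bk(t^{L^+},x).\]
It shows that the spaces $M^-$ and $M^0+M_2+L^+$ have the required properties.
\end{proof}

We call $u'\in\st{(\wh G(\mf))}$ {\em bounded} if it lies in $\st\Lambda$ for a finitely generated $\Z_p$-submodule $\Lambda\subset\wh G(\mf)$. The valuation of a bounded point is not infinitesimal. The converse holds in $\st V$ if $V$ is finite-dimensional, because $\{x\in V:v(x)\ge c\}$ is a lattice for real $c>0$.

\begin{thm}\label{infinitesimal}
Let $V\subset\wh G(\mf)$ be a finite-dimensional subspace and let $u\in\st V$. There is a bounded $u'$ such that $u-u'$ is $(\min(v(u),1),1)$-regular. In particular, for every $L\ll1$, all values of $\bk(t^L,u-u')$ are infinitesimal.
\end{thm}
\begin{proof}
The last assertion follows from the first by Lemma \ref{disjoint}. We prove the first by induction on $\dim G$. We may assume that $V$ is $D$-stable. As long as the remainder has infinitesimal valuation, we apply Proposition \ref{leading} to it. This gives
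\[u=y_1+\dots+y_i+u_i,\qquad\lambda_1\ll\dots\ll\lambda_i\ll v(u_i),\]
where $u_0=u$ and each $y_i\ne0$ is pure of infinitesimal scale $\lambda_i$. If the process stops, some $u_i$ is bounded. We then take $u'=u_i$ and use Lemma \ref{prefix}. So we assume that it does not stop.

{\em Step 1: a subgroup of $G$.} Let $Y_i\subset G_\bk$ be the Zariski closure of $y_i$. It is irreducible and different from $\{0\}$. It contains $0$, since $y_i$ specializes to $0$. For fixed $a$, the closures of $Y_a+\dots+Y_c$ increase with $c$ and stabilize at a subvariety $B_a$. The $B_a$ decrease and stabilize in turn. Fix $a$ such that $B_i=B_a=:B$ for all $i\ge a$. For large $c$, the set $Y_a+\dots+Y_c$ is dense in $B$, and its sum with $B_{c+1}$ lies in $B$. Hence $B+B\subset B$, and $B$ is a non-zero semiabelian subvariety. It is defined over $k$, being the closure of its torsion points. We have $y_i\in B(\bK)$ for $i\ge a$.

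Let $\bar u$ be the image of $u_{a-1}$ in $G/B$. It is also the image of every later $u_i$. So $\mu:=\min(v(\bar u),1)$ satisfies $\lambda_i\ll\mu$ for all $i$. By induction, there is a bounded $\bar u'$ such that $\bar x:=\bar u-\bar u'$ is $(\mu,1)$-regular. Since $G\to G/B$ is smooth, it induces a $\Q_p$-linear surjection on formal points. Hence $\bar u'$ lifts to a bounded point $u'$. Put $x:=u_{a-1}-u'$. By Lemma \ref{prefix}, it is enough to prove that $x$ is $(\lambda_a,1)$-regular.

{\em Step 2: two auxiliary fields.} Given $L\ll1$, take $L^-$ and $L^+$ for $\bar x$. Write $L^-=L_1\oplus L_2$, where $L_1$ consists of the elements which are $\lesssim\lambda_i$ for some $i$. Put
\[F':=\bk(t^{L_2+L^+},\bar x).\]
By Lemma \ref{disjoint}, every value $\alpha$ of $F'$ satisfies $\lambda_i\ll\alpha\ll1$ for all $i$.

Choose $b\ge a$ with $L_1\ll\lambda_{b+1}$. By Lemma \ref{prefix}, the tuple $(y_a,\dots,y_b)$ is $(\lambda_a,\lambda_{b+1})$-regular. Let $L_1\subset M^-+M^+$ be a corresponding inclusion, and put $F:=\bk(t^{M^+})$. Choose $c>b$ such that $Y_{b+1}+\dots+Y_c$ is dense in $B$, and put $y:=y_a+\dots+y_c$. Lemma \ref{disjoint} applies successively to
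\[F(y_a,\dots,y_b),\quad\bk(y_{b+1}),\quad\dots,\quad\bk(y_c).\]
By linear disjointness, $y$ is a generic point of $B$ over $F$. Moreover, every value $\alpha$ of $F(y)$ satisfies $\lambda_a\lesssim\alpha\lesssim\lambda_c$.

{\em Step 3: the values of $FF'(x)$.} Let $v'$ be the composite of $v$ with the quotient by the convex subgroup $\{\alpha:\alpha\lesssim\lambda_c\}$. It is trivial on $F(y)$. By Lemma \ref{disjoint}, the residue field of $FF'$ for $v'$ is $F$. Since $x-y=u_c-u'$, the points $x$ and $y$ have the same reduction for $v'$. Thus the residue field of $FF'(x)$ contains a copy of $F(y)$, which has transcendence degree $\dim B$ over $F$.

On the other hand, $\bar x$ is rational over $F'$, so $FF'(x)$ has transcendence degree at most $\dim B$ over $FF'$. We use Abhyankar's inequality (\cite{Bou}, VI, \S10.3): in an extension of valued fields, the residual transcendence degree plus the rational rank of the quotient of the value groups is at most the transcendence degree. It follows that the residue field of $FF'(x)$ is algebraic over $F(y)$, and that its value group for $v'$ is torsion modulo that of $FF'$.

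Therefore every value $\alpha$ of $FF'(x)$ for $v$ has the scale of a value of $F(y)$ or of $F'$. In both cases $\lambda_a\lesssim\alpha\ll1$. Since $L\subset M^-+(M^++L_2+L^+)$ and $M^-\ll\lambda_a$, the point $x$ is $(\lambda_a,1)$-regular.
\end{proof}

\section{Main results}

\subsection{$p$-adic uniformization of semiabelian varieties}

\begin{thm}[Raynaud, Bosch--L\"utkebohmert]\label{unif}
Let $A$ be a semiabelian variety over $K$. There is an extension $E$ of an abelian variety $J$ with good reduction by a torus $T$, and a surjective analytic homomorphism
\[\un:E^\an\longrightarrow A^\an\]
which is a local isomorphism with finitely generated kernel. Let $N_\R$ be the real cocharacter space of $T$. The valuation map of $T$ extends to a proper continuous map $\val:E^\an\to N_\R$, additive on points. Its fibre over $0$ is the generic fibre of an extension $\cG$ of a formal abelian scheme by the completion of $T$.
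\end{thm}
\begin{proof}
For abelian varieties, see \cite{BL}, Section 1 and \cite{Ber}, Section 6.5. In general, let $A'$ be the abelian quotient of $A$, uniformized by an extension $E'$ of $J$. The extension $A$ of $A'$ is given by translation invariant line bundles. By the uniformization of the dual of $A'$ (\cite{BL}, Section 6), their pull-backs to $E'$ come from translation invariant line bundles on $J$. Hence $E:=A\times_{A'}E'$ is an extension of $J$ by a torus. These line bundles extend to the smooth model of $J$, which gives $\cG$ and $\val$.
\end{proof}

\begin{rmk}\label{compact}
A torsion point of $A$ has a preimage whose image under $\val$ lies in the parallelepiped spanned by the images of a fixed set of generators of $\ker(\un)$. So all torsion points lie in a compact subset of $A^\an$.
\end{rmk}

For $w\in N_\R$, let $t^w\in T(K^\flat)$ be the point on which a character $\chi$ takes the value $t^{\langle\chi,w\rangle}$. Then $s(w):=(t^w)^\sharp$ defines a homomorphism $s:N_\R\to T(K)$ with $\val\circ s=\mathrm{id}$.

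\subsection{Limit points and Teichm\"uller points}

\begin{thm}\label{limit}
Let $\xi$ be a limit point of a finite rank subgroup $\Gamma\subset A(K)$. There are $b\in E(K)$, an algebraically closed field $\kappa\supset k$ and $\eta\in\wt G(\kappa)$ such that the point $\un(b+\theta(\eta))\in A(K_\kappa)$ lies over $\xi$.
\end{thm}
\begin{proof}
Let $\bC$ be the ring of bounded sequences in $K$ modulo those which tend to $0$ along $\cU$. It is a complete valued extension of $K$. A sequence in $E(K)$ which converges in $E^\an$ defines a point of $E(\bC)$ over its limit, compatibly with addition. We denote this point by $\lim$.

Since $\un$ is a local isomorphism, there is a sequence $P_n$ in the finite rank group $\Gamma':=\un^{-1}(\Gamma)$ which converges to a point over $\xi$. Write $\val(P_n)=w_\infty+w_n$ with $w_n\to0$. We apply Lemma \ref{finiterank} to the image of $\Gamma'$ under $P\mapsto P-s(\val(P))$. This gives
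\[P_n=s(w_\infty)+s(w_n)+\theta(a_n+u_n),\qquad a_n\in\wt G(k),\quad u_n\in V,\]
with $V$ finite-dimensional.

Let $u'=(u_n')$ be the bounded point given by Theorem \ref{infinitesimal} for $u=(u_n)$. The $u_n'$ lie in a finitely generated $\Z_p$-module, so they converge in it to a point $u_\infty$. By (\ref{thetacong}), $\theta(u_n')$ converges to $\theta(u_\infty)$ in $\cG(\cO)$. Put $b:=s(w_\infty)+\theta(u_\infty)$ and $x_n:=a_n+u_n-u_n'$. Then
\begin{equation}\label{split}
\lim P_n=b+\lim s(w_n)+\lim\theta(x_n)\quad\text{in }E(\bC).
\end{equation}

Let $L\subset\st\R$ be the $\Q$-span of the coordinates of $w=(w_n)$, so that $L\ll1$. Let $\kappa$ be the algebraic closure of $\bk(t^L,u-u')$ in $\bK$. By Theorem \ref{infinitesimal}, every non-zero element of $\kappa$ has infinitesimal valuation. The point $t^w$ lies in $T(\kappa)$. The zeroth component of $x=(x_n)$ lies in $G(\kappa)$, and hence $x\in\wt G(\kappa)$.

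Let $\cO'\subset\bK$ be the valuation ring of the elements whose valuation is non-negative or infinitesimal. It contains both $\kappa$ and $\st\cO^\flat$. By (\ref{sharp}), the map $(\alpha_n)\mapsto\lim\alpha_n^\sharp$ induces a $k$-algebra homomorphism from $\cO'$ to the valuation ring of $\bC$ modulo $p$. Its restriction to $\kappa$ lifts to an isometric $K$-embedding $j:K_\kappa\to\bC$, with $j([\alpha])=\lim\alpha_n^\sharp$. Thus $j(\theta(t^w))=\lim s(w_n)$.

For each $m$, the image of $x^{(m)}$ under this homomorphism is, modulo $\varpi$, the reduction of $\lim\wh x_n^{(m)}$. By (\ref{thetacong}), both $j(\theta(x))$ and $\lim\theta(x_n)$ are congruent to $p^m\lim\wh x_n^{(m)}$ modulo $\varpi^{m+1}$. So they are equal. With $\eta:=t^w+x$, the equality (\ref{split}) becomes $\lim P_n=j(b+\theta(\eta))$.
\end{proof}

\subsection{Proofs of Theorems \ref{intro1} and \ref{intro2}}\label{secproof}

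We no longer assume that $v(K^\times)=\R$.

\begin{thm}\label{maincoset}
Let $K$ be a complete algebraically closed valued extension of $\Q_p$, let $A$ be a semiabelian variety over $K$, and let $\Gamma\subset A(K)$ be a subgroup of finite rank. The Zariski closure $Z$ of any limit point $\xi$ of $\Gamma$ is a coset.
\end{thm}
\begin{proof}
Let $\xi$ be the limit of $P_n\in\Gamma$. Choose a complete algebraically closed extension $K'/K$ with value group $\R$, and let $\xi'$ be the limit of the $P_n$ in $A_{K'}^\an$. On an affine neighbourhood of $\xi$, write a function over $K'$ as $f=\sum c_if_i$, where the $f_i$ are defined over $K$ and the $c_i\in K'$ are linearly independent over $K$. By the equivalence of norms, $f(P_n)\to0$ if and only if all $f_i(P_n)\to0$. So the Zariski closure of $\xi'$ is $Z_{K'}$, and we may assume that $v(K^\times)=\R$.

After dividing $A$ by the identity component of the stabilizer of $Z$, we may assume that this stabilizer is finite. We have to prove that $Z$ is a point. Take $b$, $\kappa$ and $\eta$ as in Theorem \ref{limit}. Then $P:=\un(b+\theta(\eta))$ lies over the generic point of $Z$. If $\eta\in\wt G(k)$, then $P\in A(K)$ and we are done.

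Suppose that $\eta\notin\wt G(k)$. Let $g_1,\dots,g_r$ generate the ideal of $Z$ near $P$, and put
\[f_j(\nu):=g_j\big(\un(b+\theta(\eta)+\exp\nu)\big).\]
An $\cO$-algebra endomorphism $\sigma$ of $\cO_\kappa$ extends to an isometric $K$-embedding of $K_\kappa$ into itself. It commutes with $\un$, and $\sigma(P)\in Z(K_\kappa)$. So the $f_j$ satisfy the hypothesis of Proposition \ref{tangent}. Since $\un$ identifies $\mathfrak g$ with $\mathrm{Lie}(A)$, we obtain a non-zero invariant vector field $\partial$ on $A$, defined over $K$, with $(\partial g_j)(P)=0$ for all $j$. As $P$ is generic in $Z$, the derivation $\partial$ preserves the ideal of $Z$. Thus $\partial$ belongs to the Lie algebra of the stabilizer of $Z$. In characteristic $0$, this contradicts the finiteness of the stabilizer.
\end{proof}

\begin{thm}\label{mainTV}
Let $K$ be a complete algebraically closed valued extension of $\Q_p$, let $A$ be a semiabelian variety over $K$, and let $X\subset A$ be a closed subscheme. There is $c>0$ such that $d(P,X)\ge c$ for every torsion point $P\in A(K)\setminus X(K)$.
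\end{thm}
\begin{proof}
Otherwise there are torsion points $P_n\notin X(K)$ with $d(P_n,X)\to0$. By Remark \ref{compact}, they have a limit $\xi\in A^\an$ along $\cU$. The function $d(\cdot,X)$ extends continuously to $A^\an$, and its zero set is $X^\an$. So $\xi\in X^\an$. By Theorem \ref{maincoset}, the Zariski closure of $\xi$ is a coset $b+B$ contained in $X$.

The images of the $P_n$ in $(A/B)(K)$ converge along $\cU$ to the image of $b$. The group $(A/B)(K)$ has a torsion-free open subgroup, so almost all of these images are equal to each other, and hence to their limit. Thus $P_n\in b+B\subset X$ for almost all $n$, which is a contradiction.
\end{proof}

A group of positive rank can accumulate at points of $A(K)$. For a subvariety without cosets of positive dimension, such as a curve of genus at least $2$ in its Jacobian, this is the only way to approach it.

\begin{cor}
Let $K$, $A$ and $\Gamma$ be as in Theorem \ref{maincoset}, and assume that $X\subset A$ contains no coset of positive dimension. Let $P_n\in\Gamma$ lie in a compact subset of $A^\an$ and satisfy $d(P_n,X)\to0$. Then a subsequence of $(P_n)$ converges in $A(K)$ to a point of $X(K)$.
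\end{cor}
\begin{proof}
The limit along $\cU$ lies in $X^\an$. By Theorem \ref{maincoset}, its Zariski closure is a point of $X(K)$. The topology induced by $A^\an$ on $A(K)$ is the usual metrizable one, so a subsequence converges to this point.
\end{proof}

\end{document}
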